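\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{D}[thm]{Definition}

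\title[Dehn twist quotients of even exponent]{A linearity theorem for Dehn twist quotients of even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the mapping class group of the sphere with five punctures, modulo the $n$-th powers of all Dehn twists. We prove that this group is linear over $\Z$, hence residually finite, for every even $n\ge 6$, and so for every sufficiently divisible $n$. Its pure subgroup embeds discretely in $\PU(14,2)$. The embedding is the monodromy of a family of cyclic covers of quartic del Pezzo surfaces, branched along their sixteen lines.

As a corollary, we obtain infinitely many negatively curved compact K\"ahler surfaces which are not ball quotients and whose fundamental groups are linear over $\Z$.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are complex. We write $\Mod$ for the group of isotopy classes of orientation preserving homeomorphisms of the sphere with five punctures, and $\PMod$ for the subgroup, of index $120$, which fixes every puncture. We write $M$ for the moduli space of five ordered distinct points on $\PP^1$ and $\overline M$ for its Deligne--Mumford compactification. A group is \emph{linear over $\Z$} if it embeds in some $\GL_m(\Z)$. Reduction modulo primes shows that such a group is residually finite.

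\begin{D}
For $n\ge 1$, let $\DT_n$ be the normal subgroup of $\Mod$ generated by the $n$-th powers of all Dehn twists. We set $\Gamma_n=\PMod/\DT_n$.
\end{D}

The same quotient can be formed for any surface. Every homomorphism from a mapping class group to a finite group factors through it as soon as $n$ is sufficiently divisible, and so does every projective quantum representation; see the survey of Funar \cite{Fun}. A basic question is whether these quotients are residually finite, or even linear. The group $\Mod$ is linear, by the theorems of Bigelow and Krammer on braid groups (see \cite{BB}), but this says nothing about its quotients.

Their coarse geometry is well understood. Dahmani, Hagen and Sisto \cite{DHS} proved that $\Mod/\DT_n$ is a hyperbolic group for all sufficiently divisible $n$. For general surfaces, Behrstock, Hagen, Martin and Sisto \cite{BHMS} proved hierarchical hyperbolicity. Both works draw conclusions on finite quotients from the hypothesis that hyperbolic groups are residually finite. Coulon, Sisto and Wilton \cite[Question 1.1]{CSW} ask about the residual finiteness of closely related groups, as a step towards removing that hypothesis. A hyperbolic group which is not residually finite has since been announced \cite{OAI}, so one cannot expect an answer from hyperbolicity alone.

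The groups $\Gamma_n$ also occur in complex geometry. A subgroup of finite index of $\Gamma_n$ is the fundamental group of the surface $X_n$ which Hirzebruch \cite{Hir} obtained as the Kummer cover of exponent $n$ branched along the complete quadrangle. Its Chern numbers satisfy
\begin{equation}\label{chern}
3c_2(X_n)-c_1^2(X_n)=n^3(n-5)^2.
\end{equation}
The surface $X_5$ is a ball quotient, and $\Gamma_5$ is one of the lattices of Deligne and Mostow \cite{DM}. Deroin and March\'e \cite{DMa} identified its uniformizing representation with a quantum representation, and uniformized some other moduli spaces, always with exponent $5$. By \eqref{chern}, no other $X_n$ is a ball quotient. For $n>5$ we have found no proof in the literature that $\Gamma_n$ is residually finite.

In this article we answer the question for the five-punctured sphere and all even $n\ge6$. For $g\in \PU(14,2)$ we denote by $\|g\|$ the operator norm of a lift of $g$ to $\mathrm U(14,2)$, for a fixed Euclidean norm on $\C^{16}$. We denote by $|\gamma|$ the word length on $\Gamma_n$ for a fixed finite generating set, and by $\varphi$ the Euler function. Our main result is the following.

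\begin{thm}\label{main}
Let $n\ge 6$ be even. There is a representation
\[
\rho_n:\PMod\longrightarrow \PU(14,2)
\]
whose kernel is exactly $\DT_n$. Its image is discrete, and there is $\kappa>0$ such that
\[
\log\|\rho_n(\gamma)\|\ \ge\ \kappa|\gamma|-\kappa^{-1}\qquad\text{for all }\gamma\in\Gamma_n .
\]
Moreover $\Gamma_n$ embeds in $\GL_m(\Z)$, with $m=256\,\varphi(4n)$.
\end{thm}

The proof is given in Section \ref{proofmain}. We place the five points on a conic, blow them up, and take a cyclic cover of the resulting del Pezzo surface, branched along its sixteen lines. An eigenspace of the cohomology of this cover has Hodge numbers $(1,2,13)$, and its period map is an immersion on $M$ (Section \ref{family}). The branching weights are chosen so that the period map extends to an immersion on the universal cover of $X_n$ (Section \ref{boundary}). The middle Hodge number equals the dimension of $X_n$, and this forces the immersion to be injective (Section \ref{estimates}).

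Two ingredients of this plan are borrowed. The use of weighted periods, with integrality conditions along the boundary, is the method of Deligne and Mostow \cite{DM}, who apply it to covers of $\PP^1$. The injectivity argument is a Hermitian form of the fact that a complete spacelike submanifold of maximal dimension in a pseudo-hyperbolic space is a graph; see Collier, Tholozan and Toulisse \cite{CTT}, and Filip \cite{Fil} for related arguments with variations of Hodge structure on curves. Our contribution is the family of weighted surfaces and its analysis at the boundary. This analysis needs $n$ to be even and different from $2$ and $4$. We claim nothing for other exponents or for other surfaces.

The first consequence concerns the full mapping class group.

\begin{cor}\label{cor1}
For every even $n\ge 6$ the group $\Mod/\DT_n$ is linear over $\Z$ and residually finite. In particular, for all sufficiently divisible $n$ it is a hyperbolic group which is linear over $\Z$.
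\end{cor}

Mostow and Siu \cite{MS} constructed the first negatively curved compact K\"ahler surfaces which are not covered by the ball. Extending their method, Zheng \cite{Zhe} showed that $X_n$ has a K\"ahler metric of negative sectional curvature when $5$ divides $n$; see also the discussion of Bauer and Catanese \cite{BC}. These constructions do not provide faithful representations. We obtain:

\begin{cor}\label{cor2}
For every even $n\ge 6$ the group $\pi_1(X_n)$ is linear over $\Z$ and is isomorphic to a discrete subgroup of $\PU(14,2)$. Hence there are infinitely many homotopy types of negatively curved compact K\"ahler surfaces which are not ball quotients and whose fundamental group is linear over $\Z$.
\end{cor}

Every integer divides an even one, so the theorem reaches all finite covers of $M$. For a subgroup $G$ of finite index in $\PMod$, let $\overline M_G$ be the normalization of $\overline M$ in the corresponding cover of $M$.

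\begin{cor}\label{cor3}
Every subgroup of finite index of $\PMod$ contains a subgroup $G$, normal and of finite index in $\PMod$, such that $\overline M_G$ is a smooth projective surface whose fundamental group is linear over $\Z$.
\end{cor}

\section{Preliminaries}\label{prelim}

We collect here the facts needed later on the surfaces $X_n$, on period maps and on cyclic covers, and we prove a lemma on local monodromy. The letter $\Delta$ stands for a small disc centred at $0\in\C$.

\subsection{The Hirzebruch--Kummer surfaces}\label{HK}
The surface $\overline M$ is smooth and projective. Its boundary $\overline M\setminus M$ is a normal crossing divisor with ten components $\delta_{ij}$, where $\delta_{ij}$ is the locus on which the points $i$ and $j$ collide. Two components meet exactly when their pairs of indices are disjoint. The symmetric group $\mathfrak S_5$ acts transitively on the components and on the fifteen crossings. We have $\pi_1(M)=\PMod$, and the Dehn twists are the conjugates of the meridians of the $\delta_{ij}$.

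Let $K_n$ be the kernel of $\PMod\to H_1(M,\Z/n)\cong(\Z/n)^5$, and let $X_n=\overline M_{K_n}$. This is a smooth projective surface \cite{Hir}. In local coordinates, the map $X_n\to\overline M$ is $(w,u)\mapsto(w^n,u)$ over a smooth point of the boundary, and $(w,w')\mapsto (w^n,w'^n)$ over a crossing. Filling in a divisor kills its meridians, so
\begin{equation}\label{pi1}
\pi_1(X_n)=K_n/\DT_n .
\end{equation}
Let $\widetilde X_n$ be the universal cover of $X_n$ and let $\widetilde X_n^\circ$ be the preimage of $M$. Then $\widetilde X_n^\circ\to M$ is the Galois cover with group $\Gamma_n$. The action of $\Gamma_n$ extends to a faithful and properly discontinuous holomorphic action on $\widetilde X_n$, with compact quotient $\overline M$.

\subsection{Period maps}
Let $H$ be a complex vector space with a Hermitian form $h$ of signature $(14,2)$. Let $\DD$ be the manifold of flags $F^2\subset F^1\subset H$ such that $F^2$ is a positive line and $F^1$ is a $3$-dimensional subspace of signature $(1,2)$. For such a flag we put $H^{1,1}=F^1\cap (F^2)^\perp$. This is a negative definite plane, and its orthogonal complement is positive definite.

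\begin{D}
A period map on a complex manifold $X$ is a holomorphic map $X\to\DD$ such that the derivatives of the local holomorphic sections of $F^2$ are sections of $F^1$. Differentiation then defines a morphism of holomorphic vector bundles
\[
\theta:T_X\longrightarrow \Hom(F^2,F^1/F^2).
\]
The period map is nondegenerate at $x$ if $\theta$ is an isomorphism at $x$.
\end{D}

If $X$ is a surface with coordinates $w,w'$ and $\Phi$ is a local generator of $F^2$, then nondegeneracy means that $\Phi$, $\partial_w\Phi$ and $\partial_{w'}\Phi$ are linearly independent.

The next statement is the removable singularity theorem of Griffiths, in the case of trivial monodromy; see \cite[Theorem 9.5]{Gri} and \cite[Corollary 4.11]{Sch}. One passes from a complex to a real variation of Hodge structure by replacing $H$ with $H\oplus\overline H$.

\begin{thm}[Griffiths]\label{griffiths}
Let $A$ be a normal crossing divisor in a complex manifold $X$. Every period map on $X\setminus A$ extends to a period map on $X$.
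\end{thm}

\subsection{Cyclic covers}\label{cyclic}
Let $Y$ be a smooth projective surface and $D=\sum D_i$ a simple normal crossing divisor. Let $N\ge2$, and let $\Psi$ be a rational section of $K_Y^{\otimes N}$ with
\[
\mathrm{div}(\Psi)=-N\sum\mu_iD_i,\qquad 0<\mu_i<1 .
\]
Let $\widehat Y\to Y$ be the normalized cover, possibly disconnected, on which $\Psi$ has an $N$-th root $\omega$. The surface $\widehat Y$ has quotient singularities, and $\omega$ is a holomorphic $2$-form on its smooth locus. The cyclic group of the cover acts on $\omega$ through a faithful character $\chi$. Let $H$ be the $\chi$-eigenspace of $H^2(\widehat Y,\C)$, with the form $h(u,v)=\int_{\widehat Y}u\cup\overline v$.

Let $\LL$ be the $\chi$-part of the direct image of the constant sheaf on $Y\setminus D$. It is a local system of rank one. Its monodromy around a divisor along which the multivalued form $\omega$ has order $e\in\Q$ is $\exp(-2\pi i e)$.

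\begin{thm}\label{hodge}
With this notation the following hold.
\begin{enumerate}
\item $H=H^2(Y\setminus D,\LL)$.
\item The Hodge decomposition $H=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}$ is orthogonal. The form $h$ is positive on $H^{2,0}$ and $H^{0,2}$, and negative on $H^{1,1}$. Contraction with $\omega$ gives isomorphisms
\[
H^q\big(Y,\textstyle\bigwedge^qT_Y(-\log D)\big)\cong H^{2-q,q}.
\]
In particular $H^{2,0}=\C\omega$.
\item Let $(Y,D,\Psi)$ vary holomorphically over a manifold $S$, with $D$ a relative normal crossing divisor. Then the spaces $(H,h)$ form a local system, and the Hodge filtration is holomorphic and satisfies Griffiths transversality. The map $T_S\to H^{1,1}$ obtained by differentiating $\omega$ is, up to sign, the Kodaira--Spencer map $T_S\to H^1(Y,T_Y(-\log D))$.
\end{enumerate}
\end{thm}

This is the Hodge theory of cyclic covers of Esnault and Viehweg \cite[\S 3]{EV}; see also \cite[\S1]{Ara}. Indeed the $\chi$-part of the direct image of $\cO_{\widehat Y}$ is $\cO(-K_Y-D)$, so that $H^{p,q}=H^q(Y,\Omega^p_Y(\log D)\otimes\cO(-K_Y-D))$. The classes in $H$ are primitive because $\chi\ne1$, which gives the signs. The last assertion is Griffiths' formula for the differential of a period map, in its logarithmic form \cite[\S1.4]{Kat}.

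We shall compute periods as follows. Let $\tau\subset Y$ be a closed polygon whose interior avoids $D$ and each of whose sides lies in some $D_i$. Choose a lift $\widehat\tau\subset\widehat Y$. Every side of $\widehat\tau$ is fixed pointwise by a nontrivial deck transformation, so $\frac1N\sum_g\chi(g)^{-1}g\widehat\tau$ is a cycle. It defines a linear form on $H$, whose value at $\omega$ is the integral over $\tau$ of a branch of $\omega$. If $\tau$ varies continuously in a family, this linear form is flat.

\subsection{Nearby cycles}

\begin{lem}\label{nearby}
Let $s:\cX\to\Delta$ be a proper holomorphic map from a smooth threefold, with reduced central fibre $\cX_0=\sum V_j$. Let $\cD$ be a divisor with no component in $\cX_0$, such that $\cX_0+\cD$ has simple normal crossings. Assume that $s$ is smooth over $\Delta\setminus\{0\}$, and that $\cD$ is a relative normal crossing divisor there. Let $\LL$ be a local system of rank one on $\cX\setminus(\cX_0\cup\cD)$, with monodromy $\lambda_j$ around $V_j$ and nontrivial monodromy around each component of $\cD$. Assume that $\lambda_j\neq\lambda_k$ whenever $V_j$ and $V_k$ are distinct and meet.

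Then the monodromy of $H^2(\cX_s\setminus\cD,\LL)$ around $s=0$ is diagonalizable, and each of its eigenvalues is one of the $\lambda_j$.
\end{lem}
\begin{proof}
Since $s$ is proper, this cohomology group with its monodromy is the hypercohomology on $\cX_0$ of the nearby cycles of the derived direct image of $\LL$ across $\cD$. Near a point of $\cX_0$, choose coordinates with $s=z_1\cdots z_k$ and $\cD=\{z_{k+1}\cdots z_l=0\}$, where $k\le l\le 3$. The stalk of the nearby cycles at this point is the cohomology, with coefficients in $\LL$, of the subset
\[
\{z_1\cdots z_k=s,\quad z_{k+1}\cdots z_l\ne0\}
\]
of a small polydisc. This set is homotopy equivalent to a real torus of dimension $l-1$.

If $l>k$, it contains a meridian of $\cD$. If $k\ge2$, it contains a loop whose monodromy is the ratio of two distinct $\lambda_j$. In both cases the stalk vanishes, because a nontrivial local system of rank one on a torus is acyclic. If $k=l=1$ and the point lies on $V_j$, the stalk is a line in degree $0$, on which the monodromy acts by $\lambda_j$.

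So the complex of nearby cycles is a sheaf. It is the direct sum of its extensions by zero from the disjoint open subsets $V_j\setminus(\cD\cup\bigcup_{k\ne j}V_k)$ of $\cX_0$, and the monodromy acts on the $j$-th summand as the scalar $\lambda_j$. Taking cohomology proves the lemma.
\end{proof}

\section{Estimates for nondegenerate period maps}\label{estimates}

In this section we bound the distance between two points in terms of their periods. Let $X$ be a connected complex surface with a period map which is nondegenerate everywhere. Consider the circle bundle
\[
\Sigma=\{(x,v)\ :\ x\in X,\ v\in F^2_x,\ h(v,v)=1\}.
\]
We call a tangent vector $(\dot x,\dot v)$ to $\Sigma$ \emph{horizontal} if $h(\dot v,v)=0$. This defines a connection on $\Sigma$. For a horizontal vector we have $\dot v\in F^1_x\cap v^\perp=H^{1,1}_x$, and $\dot v$ represents $\theta(\dot x)v$. Therefore
\begin{equation}\label{metric}
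|\dot x|^2=-h(\dot v,\dot v)
\end{equation}
is a Riemannian metric on $X$. We denote its distance by $d$.

Given $x\in X$, put $H_-=H^{1,1}_x$ and $H_+=H_-^\perp$. We write $v=v_++v_-$ accordingly, and we set $|v_\pm|^2=\pm h(v_\pm,v_\pm)$ and $\|v\|_x^2=|v_+|^2+|v_-|^2$.

\begin{propo}\label{distance}
Assume that the metric \eqref{metric} is complete. Then for all $x\in X$ and $(y,v)\in\Sigma$ we have
\[
\|v\|_x^2\ \ge\ \cosh\big(2d(x,y)\big).
\]
\end{propo}
\begin{proof}
Fix $x$ and define $P:\Sigma\to H_-$ by $P(y,v)=v_-$. For a horizontal vector $(\dot y,\dot v)$, formula \eqref{metric} reads
\begin{equation}\label{expand}
|\dot v_-|^2=|\dot y|^2+|\dot v_+|^2 .
\end{equation}
So $dP$ is injective on each horizontal space. Both this space and $H_-$ have real dimension $4$, hence $dP$ maps one isomorphically onto the other. In particular $\Sigma_0=P^{-1}(0)$ is a submanifold of dimension $1$.

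Let $\sigma\in\Sigma$. The segment $t\mapsto(1-t)P(\sigma)$ has, for small $t\ge0$, a unique horizontal lift starting at $\sigma$. By \eqref{expand}, the projection of this lift to $X$ has length at most $|P(\sigma)|$. By completeness the lift stays in a compact subset of $\Sigma$, so it is defined on all of $[0,1]$. Its endpoint lies in $\Sigma_0$, depends continuously on $\sigma$, and equals $\sigma$ if $\sigma\in\Sigma_0$. Thus $\Sigma_0$ is a retract of the connected manifold $\Sigma$, and it is connected.

The fibre of $\Sigma$ over $x$ is a circle contained in $\Sigma_0$. It is open and closed in $\Sigma_0$, so it equals $\Sigma_0$. Hence the lift starting at $\sigma=(y,v)$ projects to a path from $y$ to $x$.

Along this lift write $|v_-|=\sinh r$, so that $|v_+|=\cosh r$. Since $v_-$ moves along a ray, $|\dot v_-|=|\dot r|\cosh r$. Also $|\dot v_+|\ge|\dot r|\sinh r$. Then \eqref{expand} gives $|\dot y|\le|\dot r|$. The function $r$ decreases from its initial value $r_0$ to $0$, so $d(x,y)\le r_0$. Finally $\|v\|_x^2=\cosh 2r_0$.
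\end{proof}

\section{The auxiliary family}\label{family}

We now construct the representation $\rho_n$ and its period map over $M$. From here on $n\ge6$ is even, and
\begin{equation}\label{weights}
\alpha=\frac1n,\qquad a=\frac14+\frac{5\alpha}2,\qquad b=\frac14-\frac\alpha2,\qquad c=\frac14+\frac\alpha2,\qquad N=4n .
\end{equation}
The numbers $a,b,c$ lie in $(0,1)\cap\frac1N\Z$, and they satisfy
\begin{equation}\label{relations}
2a+10b=3,\qquad a+4b=1+c,\qquad c+3b=1-\alpha .
\end{equation}

\subsection{The sixteen lines}
Let $t=(t_1,\dots,t_5)$ be distinct complex numbers. The points $p_i=(t_i,t_i^2)$ lie on the conic $q=0$, and the line through $p_i$ and $p_j$ is $\ell_{ij}=0$, where
\[
q=y-x^2,\qquad \ell_{ij}=y-(t_i+t_j)x+t_it_j .
\]
Let $Y_t$ be the blow-up of $\PP^2$ at the $p_i$. It is a del Pezzo surface of degree $4$. Its sixteen lines are the exceptional curves $E_i$ and the strict transforms $Q$ and $L_{ij}$ of the conic and of the lines $\ell_{ij}=0$. Let $D_t$ be their sum.

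Each line has self-intersection $-1$. The only other nonzero intersection numbers among them are
\[
Q\cdot E_i=E_i\cdot L_{ij}=L_{ij}\cdot L_{kl}=1\qquad(i,j,k,l\text{ distinct}).
\]
In particular no three lines meet pairwise, and $D_t$ has simple normal crossings.

Consider the multivalued form
\begin{equation}\label{omega}
\omega_t=q^{-a}\prod_{i<j}\ell_{ij}^{-b}\ dx\wedge dy .
\end{equation}
By \eqref{relations} it has order $0$ along the line at infinity and order $1-a-4b=-c$ along each $E_i$. So
\[
\mathrm{div}(\omega_t^N)=-N\Big(aQ+b\sum L_{ij}+c\sum E_i\Big),
\]
and Subsection \ref{cyclic} applies with $\Psi=\omega_t^N$. Let $H_t$ be the resulting Hermitian space.

\subsection{The representation}\label{rep}
Every automorphism of the conic extends uniquely to $\PP^2$. So the pairs $(Y_t,D_t)$ form a family over $M$, obtained by fixing three of the five points on the conic. On each fibre the section $\Psi$ is determined by its divisor up to a scalar. These sections span a line bundle on $M$. As $\mathrm{Pic}(M)=0$, this bundle has a global generator, and Theorem \ref{hodge} gives a local system on $M$ with fibre $(H,h)$. We define
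\[
\rho_n:\PMod\to\PU(H,h)
\]
to be its projective monodromy.

Two generators over an open subset of $M$ differ by a nowhere vanishing holomorphic function. A local $N$-th root of this function identifies the two covers, uniquely up to a deck transformation, and deck transformations act on $H$ by scalars. Hence the projective monodromy and the period map can be computed with any local generator, for instance with \eqref{omega}. The weights do not depend on the numbering of the points. So every local statement about the projective monodromy or about $\theta$ is invariant under $\mathfrak S_5$.

\begin{propo}\label{interior}
The Hodge numbers of $H_t$ are $(1,2,13)$, so $h$ has signature $(14,2)$. The period map on the universal cover of $M$ is nondegenerate everywhere.
\end{propo}
\begin{proof}
Write $Y=Y_t$ and $D=D_t$. The conic and the ten lines form a plane curve of degree $12$ with multiplicity $5$ at each $p_i$. It follows that $D\sim-4K_Y$. By Theorem \ref{hodge},
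\[
H^{0,2}\cong H^2(Y,\cO(-K_Y-D))=H^2(Y,\cO(3K_Y)).
\]
This space is dual to $H^0(Y,\cO(-2K_Y))$, of dimension $1+3K_Y^2=13$.

The quotient $T_Y/T_Y(-\log D)$ is the direct sum of the normal bundles of the sixteen lines. Each of them is $\cO_{\PP^1}(-1)$, which has no cohomology. So $H^{1,1}\cong H^1(Y,T_Y)$. For a blow-up of the plane we have
\[
H^1(Y,T_Y)=\mathrm{coker}\Big(H^0(\PP^2,T_{\PP^2})\to\bigoplus_{i=1}^5T_{p_i}\PP^2\Big),
\]
and the Kodaira--Spencer class of a motion of the $p_i$ is, up to sign, the class of their velocities. As no three of the $p_i$ are collinear, the cokernel has dimension $10-8=2$.

It remains to see that the Kodaira--Spencer map is injective on $T_M$. Suppose that the velocities are tangent to the conic and are the values of a vector field $\xi$ on $\PP^2$. The normal component of $\xi$ along the conic is a section of $\cO_{\PP^1}(4)$ with five zeros, so it vanishes. Then $\xi$ restricts to a vector field on the conic, and the motion is trivial in $M$ to first order.
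\end{proof}

\section{Estimates at the boundary}\label{boundary}

The aim of this section is to control the monodromy and the periods of $\omega_t$ when two of the five points collide. In the first two subsections, $t_3,t_4,t_5$ are fixed, distinct and nonzero, and
\[
t=(0,s,t_3,t_4,t_5),\qquad s\in\Delta .
\]
This disc meets $\delta_{12}$ transversally at $s=0$. Degenerations of del Pezzo surfaces together with their lines are studied in general in \cite{HKT}; the one we need is simple enough to be described by hand.

\subsection{A semistable model}
Blow up $\PP^2\times\Delta$ along the sections $p_1,p_3,p_4,p_5$. In the chart with coordinates $(x,m,s)$, where $y=mx$, the strict transform of the section $p_2$ is $x=m=s$. Blow it up as well. We obtain a smooth family $\cY\to\Delta$ whose fibre over $s\neq0$ is $Y_t$. Let $Y_0$ be its central fibre, and let $R\subset Y_0$ be the strict transform of the exceptional curve over $p_1$.

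Let $\cQ$, $\cE_i$, $\cL_{ij}$ be the closures in $\cY$ of the sixteen lines. The multivalued $3$-form $\Theta=\omega_t\wedge ds$ has divisor
\[
-a\cQ-b\sum\cL_{ij}-c\sum\cE_i .
\]

\begin{propo}\label{model}
There is a smooth threefold $\cX$, obtained from $\cY$ by blowing up curves in the central fibre, with the following properties.
\begin{enumerate}
\item The central fibre of $\cX$ is reduced, with six components $Y_0,Z,W_2,\dots,W_5$.
\item These components and the strict transforms of the sixteen surfaces above form a simple normal crossing divisor.
\item The order of $\Theta$ is $0$ along $Y_0$, $\alpha$ along $Z$, $\frac12-\alpha$ along $W_2$, and $\frac12+\alpha$ along $W_3,W_4,W_5$.
\item The $W_k$ are pairwise disjoint.
\end{enumerate}
\end{propo}
\begin{proof}
Put
\[
\cA_2=\cE_1,\quad \cB_2=\cE_2,\qquad\text{and}\qquad \cA_k=\cL_{2k},\quad\cB_k=\cL_{1k}\quad\text{for }k=3,4,5 .
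\]
In the chart above, before the last blow-up, the equations of $\cA_2$, and of $\cA_k$ and $\cB_k$ for $k\geq3$, are respectively
\begin{equation}\label{equations}
x=0,\qquad x(m-t_k-s)+st_k=0,\qquad m=t_k .
\end{equation}

\emph{The central fibre of $\cY$.}
Each of the twelve surfaces other than the $\cA_k$ either contains or avoids each section that is blown up after it appears. So these twelve surfaces are smooth over $\Delta$. Let $C_k$ be the central fibre of $\cB_k$.

The surface $\cA_2$ meets the section $p_2$ transversally at one point. For $k\ge3$, the family of lines $\ell_{2k}=0$ contains the sections $p_2$ and $p_k$, and meets the section $p_1$ transversally at one point. So every $\cA_k$ is a $\PP^1$-bundle over $\Delta$ blown up at one point. It is smooth, and its central fibre is $R+C_k$.

The twelve smooth central fibres have the same intersection numbers as the corresponding lines of $Y_t$. Hence they form a simple normal crossing divisor, and the $C_k$ are pairwise disjoint. The class of $R$ is the specialization of $E_1-E_2$. So $R$ meets each $C_k$ transversally at one point $r_k$, and it is disjoint from the other eight curves.

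\emph{Transversality.}
For $j\ne k$, the surfaces $\cA_j$ and $\cA_k$ are disjoint over $s\ne0$. So $\cA_k$ cuts on the smooth surface $\cA_j$ a multiple of $R$. By \eqref{equations}, the conormal directions of the four surfaces $\cA_k$ at a general point $(0,m,0)$ of $R$ are
\[
dx\qquad\text{and}\qquad (m-t_k)\,dx+t_k\,ds\quad(k=3,4,5).
\]
No two of them are proportional if $m\neq0$. So the multiple is $1$. Since $R$ is smooth, $\cA_j$ and $\cA_k$ are transverse at every point of $R$.

In the same way $\cA_k$ cuts on $\cB_k$ a multiple of $C_k$, and the multiple is $1$. For $k=2$ this holds because $\cB_2$ cuts on $\cA_2$ the exceptional curve of the blow-up of a point. For $k\ge3$, the equation of $\cA_k$ in \eqref{equations} restricts to $s(t_k-x)$ on $\cB_k$.

\emph{Local equations along $C_k$.}
Near $r_k$, choose coordinates $(u,v,s)$ with $\cB_k=\{v=0\}$ and $R=\{u=s=0\}$. The surface $\cA_k$ has an equation $fuv+gs=0$. Its restrictions to $s=0$ and to $v=0$ show that $f$ and $g$ are units. Multiplying $u$ by a unit, we get
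\begin{equation}\label{node}
\cA_k=\{s=uv\}.
\end{equation}
Near any other point of $C_k$ we get in the same way coordinates with
\begin{equation}\label{triple}
Y_0=\{s=0\},\qquad \cB_k=\{v=0\},\qquad \cA_k=\{v=s\}.
\end{equation}
At most one more of the sixteen surfaces passes through such a point, and we may take it to be $\{u=0\}$. Away from $R$ and the $C_k$, the sixteen surfaces and $Y_0$ already have normal crossings.

\emph{The blow-ups.}
Blow up $R$. The exceptional divisor $Z$ is ruled over $R$. The strict transforms of $Y_0$ and of the $\cA_k$ meet $Z$ transversally along sections. The four sections given by the $\cA_k$ are pairwise disjoint. The section given by $Y_0$ meets the one given by $\cA_k$ only over $r_k$. The strict transform of $\cB_k$ meets $Z$ transversally along the fibre over $r_k$. So the divisor has normal crossings at all points of $Z$, except at the four points where $Y_0$ and some $\cA_k$ meet on $Z$. At such a point we put $s=uz$ in \eqref{node} and find
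\begin{equation}\label{triple2}
Z=\{u=0\},\qquad Y_0=\{z=0\},\qquad\cB_k=\{v=0\},\qquad\cA_k=\{v=z\}.
\end{equation}

Now blow up the strict transforms of the four disjoint curves $C_k$, and call $W_k$ the exceptional divisors. By \eqref{triple} and \eqref{triple2}, this separates $Y_0$, $\cB_k$ and $\cA_k$, and it yields a simple normal crossing divisor. At the general point of each of the five centres the central fibre is smooth, so the new central fibre is reduced.

The blow-up of a smooth curve in a smooth threefold has discrepancy $1$. The curve $R$ lies in the four surfaces $\cA_k$, and $C_k$ lies in $\cA_k$ and $\cB_k$ but not in $Z$. Thus the order of $\Theta$ is $1-c-3b$ along $Z$, $1-2c$ along $W_2$, and $1-2b$ along the other $W_k$. By \eqref{weights} and \eqref{relations} these are the stated values.
\end{proof}

\subsection{The monodromy and a bound for the norm}

\begin{propo}\label{monodromy}
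Let $T$ be the monodromy around $s=0$ of the local system $H_t$ defined by \eqref{omega}. Then $T^n=1$. Moreover $h(\omega_t,\omega_t)$ stays between two positive constants as $s\to0$.
\end{propo}
\begin{proof}
On the complement in $\cX$ of the divisor of Proposition \ref{model}, consider the cover defined by the $N$-th root $\Theta$ of $\Theta^N$. It restricts on each fibre to the cover defined by $\omega_t$. So the local systems $\LL$ of the fibres come from one local system, whose monodromies are given by the orders of $\Theta$.

The monodromies around the sixteen horizontal surfaces are nontrivial. Since $0<\alpha<\frac14$, the four numbers
\begin{equation}\label{exponents}
0,\qquad\alpha,\qquad\tfrac12-\alpha,\qquad\tfrac12+\alpha
\end{equation}
are distinct modulo $\Z$. The $W_k$ are pairwise disjoint. Hence Lemma \ref{nearby} applies. It shows that $T$ is diagonalizable, with eigenvalues of the form $\exp(-2\pi ie)$ for $e$ in the list \eqref{exponents}. As $n$ is even, $ne$ is an integer for each such $e$. So $T^n=1$.

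We have $h(\omega_t,\omega_t)=N\int_{Y_t}\omega_t\wedge\overline{\omega_t}$. On the unit ball of $\C^2$, the functions $|q|$ and $|\ell_{ij}|$ are bounded above independently of $s$. This gives the lower bound.

For the upper bound, cover the central fibre of $\cX$ by finitely many polydiscs. We choose them so that on each of them $s=z_1\cdots z_k$ and, up to a bounded factor,
\[
\Theta=\prod_{j\le k}z_j^{e_j}\prod_{i>k}z_i^{-\mu_i}\ dz_1\wedge dz_2\wedge dz_3 ,
\]
with $e_j$ in the list \eqref{exponents} and $0\le\mu_i<1$. Only the component $Y_0$ has order $0$, so we can number the coordinates so that $e_j>0$ for $2\le j\le k$. The fibre over $s\neq0$ projects injectively to the $(z_2,z_3)$-plane. Up to a bounded factor, on this fibre
\[
\omega_t=z_1^{e_1}\prod_{2\le j\le k}z_j^{e_j-1}\prod_{i>k}z_i^{-\mu_i}\ dz_2\wedge dz_3 .
\]
The factor $z_1^{e_1}$ is bounded and all other exponents exceed $-1$. So the integral of $\omega_t\wedge\overline{\omega_t}$ over the polydisc is bounded independently of $s$.
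\end{proof}

\subsection{A bound for a vanishing period}\label{vanishing}
We now take
\begin{equation}\label{corner}
t=(0,\,s,\,1,\,2,\,2+s'),\qquad |s|,|s'|<\tfrac1{10} .
\end{equation}
Then $(s,s')$ are coordinates on $\overline M$ centred at the crossing $\delta_{12}\cap\delta_{45}$. Let $U$ be the convex set of real pairs with $0<2s<s'<\frac1{10}$. For $(s,s')\in U$ consider the real triangle
\[
\tau=\{(x,y)\in\mathbb R^2\ :\ x<y<2x,\quad \ell_{25}(x,y)>0\}.
\]
It has a vertex at $p_1$, and its sides lie on the lines $\ell_{13}=0$, $\ell_{14}=0$ and $\ell_{25}=0$.

\begin{lem}\label{period}
The triangle $\tau$ avoids the conic and the ten lines, and its closure in $Y_t$ is a quadrilateral with sides on $E_1,L_{13},L_{25},L_{14}$. The integral $I(s,s')=\int_\tau|\omega_t|$ has the following properties.
\begin{enumerate}
\item For fixed $s'$ we have $I(s,s')=O(s^\alpha)$ as $s\to0$.
\item There is $c_0>0$ such that $I(s,s')\ge c_0s^\alpha$ for all $(s,s')\in U$.
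\end{enumerate}
\end{lem}
\begin{proof}
Put $y=mx$ and $x=s\xi$. Then $\tau$ is given by
\[
1<m<2,\qquad 0<\xi<\xi_0=\frac{t_5}{s+t_5-m},
\]
and for $k,l\in\{3,4,5\}$ we have
\begin{gather*}
q=x(m-x),\qquad \ell_{12}=x(m-s),\qquad\ell_{1k}=x(m-t_k),\\
\ell_{2k}=s\,g(t_k),\qquad \ell_{kl}=q+(x-t_k)(x-t_l),
\end{gather*}
where $g(u)=(m-s)\xi+(1-\xi)u$. Note that $g(t_5)=t_5(1-\xi/\xi_0)$.

We claim that the functions
\begin{equation}\label{factors}
m-x,\qquad m-s,\qquad t_5-m,\qquad g(t_3),\qquad g(t_4),\qquad \ell_{kl}
\end{equation}
are strictly positive for $1\le m\le2$, $0\le\xi\le\xi_0$ and $0\le 2s<s'$. Indeed $x\le s(2+s')/(s+s')<1$, which settles all of them except $g(t_3)$ and $g(t_4)$. The function $g$ is affine in $u$. Its values at $0$ and at $t_5$ are nonnegative and not both zero. As $0<t_3<t_4<t_5$, the claim follows. This proves the assertions on $\tau$.

Since $dx\wedge dy=x\,dx\wedge dm$, the relations \eqref{relations} give
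\[
I(s,s')=s^{\alpha}\int_1^2\!\!\int_0^{\xi_0}\xi^{-c}\Big(1-\frac\xi{\xi_0}\Big)^{-b}(m-1)^{-b}(2-m)^{-b}\,G\ d\xi\,dm ,
\]
where $G$ is a product of negative powers of $t_5$ and of the functions \eqref{factors}.

Fix $s'$. By the claim and compactness, $G$ and $\xi_0$ are bounded for $0\le s\le s'/3$. Since $b,c<1$, this proves (1). Next, $\xi_0>1$, and for $\xi\le1$ the functions \eqref{factors} are bounded above by an absolute constant. So the integrand is bounded below on $0<\xi<1$ by a positive constant independent of $(s,s')$. This proves (2).
\end{proof}

\section{The proof of the main theorem}\label{proofmain}

We first put together the results of Sections \ref{family} and \ref{boundary}, to obtain a nondegenerate period map on all of $\widetilde X_n$. We then apply Section \ref{estimates}. The corollaries are proved at the end.

\subsection{The extended period map}

\begin{thm}\label{extended}
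Let $n\ge6$ be even. Then $\rho_n$ factors through $\Gamma_n$, and there is a $\rho_n$-equivariant period map $\widetilde X_n\to\DD$ which is nondegenerate everywhere.
\end{thm}
\begin{proof}
By Proposition \ref{monodromy} and the symmetry under $\mathfrak S_5$, the representation $\rho_n$ kills the $n$-th power of the meridian of every $\delta_{ij}$. So it factors through $\Gamma_n$, and the period map descends to $\widetilde X_n^\circ$. By Theorem \ref{griffiths} it extends to $\widetilde X_n$. The extension is equivariant by continuity.

We show that it is nondegenerate over the crossing $\delta_{12}\cap\delta_{45}$. We use the coordinates \eqref{corner} and the form \eqref{omega}. The affine map $(x,y)\mapsto(2-x,\,y-4x+4)$ preserves $q$, changes the sign of $dx\wedge dy$, and exchanges the functions $\ell_{ij}$ attached to $(t_i)$ and to $(2-t_i)$. After a renumbering of the points it gives an automorphism of our family, compatible with $\omega_t^N$, over the involution
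\begin{equation}\label{symmetry}
(s,s')\longmapsto(-s',-s).
\end{equation}

A point of $\widetilde X_n$ over the crossing has a neighbourhood which is a bidisc with coordinates $(w,w')$, where $s=w^n$ and $s'=w'^n$. By Proposition \ref{monodromy} and \eqref{symmetry}, the local system $H_t$ is constant on $\{ww'\ne0\}$. So the class of $\omega_t$ is a holomorphic function $\Phi(w,w')$ on this set, with values in a fixed Hermitian space $H$.

Let $\Phi_0$ be a holomorphic generator of the extended line bundle $F^2$ on the bidisc, and write $\Phi=f\Phi_0$. The function $h(\Phi_0,\Phi_0)$ is continuous and positive. By Proposition \ref{monodromy}, both $f$ and $1/f$ are bounded as $w\to0$, for each fixed $w'\ne0$. By \eqref{symmetry} the same holds with $w$ and $w'$ exchanged. Hence the Laurent series of $f$ and of $1/f$ contain no negative powers of $w$ or $w'$. So $\Phi$ extends holomorphically to the bidisc and generates $F^2$ there. In particular $\Phi(0,0)\ne0$.

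Consider the points with $w,w'>0$ and $(w^n,w'^n)\in U$. They form a simply connected set, over which the polygon of Lemma \ref{period} varies continuously. Each factor of \eqref{omega} has constant sign on $\tau$, so a branch of $\omega_t$ has constant argument. By Subsection \ref{cyclic} there is a linear form $\phi$ on $H$ such that, at all these points,
\[
\phi\big(\Phi(w,w')\big)=I(w^n,w'^n).
\]
Note that $s^\alpha=w$. For every small $w'>0$, part (1) of Lemma \ref{period} gives $\phi(\Phi(0,w'))=0$. Part (2) then gives $\phi(\partial_w\Phi(0,w'))\ge c_0$. Letting $w'\to0$, we obtain at the origin
\[
\phi(\Phi)=0,\qquad\phi(\partial_{w'}\Phi)=0,\qquad\phi(\partial_w\Phi)\ne0 .
\]
The involution \eqref{symmetry} lifts to $(w,w')\mapsto(\eta w',\eta w)$ with $\eta^n=-1$. So there is also a linear form $\phi'$ such that, at the origin,
\[
\phi'(\Phi)=0,\qquad\phi'(\partial_{w}\Phi)=0,\qquad\phi'(\partial_{w'}\Phi)\ne0 .
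\]
Since $\Phi(0,0)\neq0$, the vectors $\Phi$, $\partial_w\Phi$, $\partial_{w'}\Phi$ are linearly independent at the origin. By the symmetry under $\mathfrak S_5$, the period map is nondegenerate over all fifteen crossings.

Finally, $\theta$ is a morphism between two bundles of rank $2$ on $\widetilde X_n$. So the period map degenerates exactly on the zero divisor of $\det\theta$. By Proposition \ref{interior} this divisor lies over the boundary of $M$, and it is invariant under $\Gamma_n$. If it were nonempty, it would therefore contain the whole preimage of some $\delta_{ij}$. This is impossible, because $\delta_{ij}$ contains a crossing.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
The metric \eqref{metric} on $\widetilde X_n$ is invariant under $\Gamma_n$, which acts cocompactly. So it is complete, and Proposition \ref{distance} applies.

Let $x\in\widetilde X_n$, let $v\in F^2_x$ satisfy $h(v,v)=1$, and let $\gamma\in\Gamma_n$. A lift of $\rho_n(\gamma)$ to $\mathrm U(H,h)$ sends $v$ to a unit vector of $F^2_{\gamma x}$. Since $\|v\|_x=1$, the operator norm associated with $\|\cdot\|_x$ satisfies
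\begin{equation}\label{final}
\|\rho_n(\gamma)\|_x^2\ \ge\ \cosh\big(2d(x,\gamma x)\big).
\end{equation}
If $\rho_n(\gamma)=1$, then \eqref{final} shows that $\gamma$ fixes every point $x$. So $\gamma=1$. This proves that the kernel of $\rho_n$ on $\PMod$ is $\DT_n$.

Now fix $x$. By \eqref{final} we have $\log\|\rho_n(\gamma)\|_x\ge d(x,\gamma x)-\frac12\log2$. By the \v Svarc--Milnor lemma, the map $\gamma\mapsto\gamma x$ is a quasi-isometry. This gives the lower bound in the theorem. In particular only finitely many elements of the image have norm below a given bound, so the image is discrete.

It remains to prove integrality. Let $\zeta=\exp(2\pi i/N)$, and let $\Lambda$ be the intersection of $H$ with the image of $H^2(\widehat Y,\Z[\zeta])$ in $H^2(\widehat Y,\C)$. It is a finitely generated torsion-free $\Z[\zeta]$-module, stable under the monodromy of the local system of Subsection \ref{rep}. Since $\chi$ takes values in $\Z[\zeta]$, we have $\Lambda\otimes_{\Z[\zeta]}\C=H$. Hence $\End_{\Z[\zeta]}(\Lambda)$ is a free abelian group of rank $16^2\varphi(N)$, and it spans $\End(H)$ over $\C$. The group $\PMod$ acts on it by conjugation. An element acts trivially exactly when its monodromy is scalar, that is, when it lies in $\DT_n$. So $\Gamma_n$ embeds in $\GL_m(\Z)$ with $m=256\,\varphi(4n)$. \qed

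\subsection{The proof of Corollary \ref{cor1}}
The group $\Gamma_n$ has index $120$ in $\Mod/\DT_n$. The representation induced from a faithful one is faithful, so $\Mod/\DT_n$ embeds in $\GL_{120m}(\Z)$. Hyperbolicity for sufficiently divisible $n$ is the theorem of \cite{DHS} recalled in the introduction. \qed

\subsection{The proof of Corollary \ref{cor2}}
By \eqref{pi1} the group $\pi_1(X_n)$ is a subgroup of $\Gamma_n$, which gives the first assertion. Let $n$ run over the positive multiples of $10$. The surfaces $X_n$ have K\"ahler metrics of negative curvature by \cite{Zhe}, and they are not ball quotients by \eqref{chern}. Their Euler characteristics $n^3(2n^2-10n+15)$ are pairwise distinct. \qed

\subsection{The proof of Corollary \ref{cor3}}
The given subgroup contains a normal subgroup $G_0$ of finite index in $\PMod$. Choose an even $n\ge6$ divisible by this index, and put $G=G_0\cap K_n$. Then $\DT_n\subset G$. By \eqref{pi1}, the group $G/\DT_n$ is the fundamental group of a finite unramified cover of $X_n$. This cover is smooth, projective and finite over $\overline M$, and over $M$ it is the cover associated with $G$. So it is $\overline M_G$. Its fundamental group lies in $\Gamma_n$, and is therefore linear over $\Z$. \qed

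\end{document}
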